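# Sparse induced subgraphs of graphs without long holes, in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all fixed $t$ and $k$, we show that a maximum-weight induced subgraph of treewidth less than $k$, satisfying a fixed CMSO$_2$ property, can be found in polynomial time in graphs with no induced cycle longer than $t$. In particular, Maximum Weight Independent Set and Feedback Vertex Set are solvable in polynomial time in $P_t$-free graphs for every $t$. For general $t$, only quasi-polynomial algorithms were known.

## 1. Introduction

A *hole* is an induced cycle of length at least four. Fix an integer $k$ and a CMSO$_2$ formula $\psi$ with one free vertex-set variable. In the problem $(\mathrm{tw}<k,\psi)$-MWIS [9], the input is a graph $G$ with rational vertex weights $w$. The task is to find sets $X\subseteq F\subseteq V(G)$ such that $G[F]$ has treewidth less than $k$, $G[F]\models\psi(X)$, and $w(X)$ is maximum, or to report that none exist. Special cases include Maximum Weight Independent Set and, by complementation, Feedback Vertex Set.

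**Previous results.**

- Abrishami, Chudnovsky, Pilipczuk, Rzążewski and Seymour [1] solved the problem in polynomial time in graphs with no hole longer than 5 and no induced *extended $C_5$*. The latter is a 5-hole together with a vertex adjacent to one or two consecutive vertices of it.
- Maximum Weight Independent Set is polynomial in $P_5$-free graphs [17] and $P_6$-free graphs [12]. It is also polynomial in $P_t$-free graphs that exclude a fixed induced biclique; see [6].
- The general problem is polynomial in $P_6$-free graphs [5] and in $P_7$-free graphs of bounded clique number [4].
- For arbitrary $t$, the best algorithms are quasi-polynomial [10, 18, 11]. They take time $n^{O(\log^2 n)}$ in $P_t$-free graphs and $n^{O(\log^3 n)}$ in graphs with no hole longer than $t$. The recent papers [6, 8] record polynomial time as open, even for independent sets.

**Theorem 1.1.** *For all fixed $t$, $k$ and $\psi$, the problem $(\mathrm{tw}<k,\psi)$-MWIS can be solved in polynomial time in graphs with no hole longer than $t$.*

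This removes the extended-$C_5$ hypothesis from the main theorem of [1] and replaces 5 by an arbitrary constant. A $P_t$-free graph has no hole longer than $t$, so the theorem also settles $P_t$-free graphs for every $t$. Our exponent is a very large function of $t$ and $k$. On the class treated in [1], the $n^{O(k)}$ algorithm given there remains faster.

**Outline.** We list all vertex sets that have a description of bounded length. A listed set is useful if it contains only boundedly many vertices of the unknown solution. The main structural result, Theorem 5.5, says that a set which is hard to cover by such sets has two anticomplete subsets that are also hard to cover. Sections 3–5 prove this and deduce that every bramble can be hit cheaply. Section 6 turns that into a recursive decomposition, and Section 7 gives the algorithm.

**Credit.** Containers, and dynamic programming with a canonical optimum, come from [1]. The treatment of CMSO$_2$ follows [9]. Lemma 2.1 is the blob lemma of [11], and Lemma 2.3 is Gyárfás' path argument [13]. Lemma 2.6 adapts the $\varepsilon$-net argument of [15]. Subadditive set functions were used to find anticomplete pairs in [16]. Hitting a family of small dominating sets, as in Proposition 4.3, parallels [14, 6]. The use of initial segments in Lemma 5.3 is inspired by [3].

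## 2. Preliminaries

Fix $t\ge4$ and $k\ge1$. Throughout, $G=(V,E)$ is an $n$-vertex graph with no hole longer than $t$. *Constants* and *bounded* quantities depend only on $t$ and $k$, and subscripts, as in $O_a(1)$, show further dependence. Thresholds described as "large enough" never depend on the graph. Every statement also applies to induced subgraphs of $G$.

Two vertex sets *touch* if they intersect or an edge joins them. Otherwise they are *anticomplete*. An *anticomplete family* is a family of pairwise anticomplete sets. We identify a vertex with its singleton. Connected sets are nonempty. A set *hits* a family if it meets every member.

We use Ramsey's theorem, the minimax theorem, and the following two facts.

- **Sauer–Shelah lemma.** A family of more than $(\ell+1)^t$ subsets of $[\ell]$ shatters some set of size $t$.
- **Majority theorem** [2]. Given $2r-1$ linear orders on a finite set $Y$, there is $U\subseteq Y$ of size $O_r(1)$ such that every $y\in Y$ has some $u\in U$ with $y\le u$ in at least $r$ of the orders.

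### 2.1 Links, rings and brambles

Let $A,B$ be anticomplete connected sets. A *link* from $A$ to $B$ is an induced path $q_1\dots q_\ell$, with $\ell\geq1$, in which $q_1$ is the only vertex touching $A$ and $q_\ell$ is the only vertex touching $B$. Every connected set touching both $A$ and $B$ contains a link. The *head* of a link consists of its first $\min(\ell,t)$ vertices.

A *ring* is a cyclic sequence of at least four connected sets in which two terms touch exactly when they are consecutive.

**Lemma 2.1.** *Every ring has at most $t$ terms.*

*Proof.* Among rings with more than $t$ terms, minimize the sum of the sizes of the terms, and then maximize the number of terms. Any term can be replaced by the vertices of a link inside it between its two neighbours. Hence all terms are singletons, and they form a hole longer than $t$. ∎

**Lemma 2.2.** *If two links from $A$ to $B$ each have at least $t$ vertices, then their heads touch.*

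*Proof.* The links $q_1q_2\dots$ and $q'_1q'_2\dots$ touch, since otherwise their vertices form a ring with $A$ and $B$ that has more than $t$ terms. Choose touching $q_i,q'_j$ with $i+j$ minimum. If $i+j>2$, then $A,q_1,\dots,q_i,q'_j,\dots,q'_1$ is a ring, so $i+j<t$. ∎

A *bramble* is a family of pairwise touching connected sets.

**Lemma 2.3.** *For every nonempty bramble, some connected set of at most $t$ vertices touches all its members.*

*Proof.* Suppose not. We grow an induced path $p_1\dots p_m$ indefinitely. We maintain a component $D$ of $G-N[\{p_1,\dots,p_{m-1}\}]$ that contains a member and touches $p_m$. Start with $p_1$ in a member.

Let $P$ consist of the last $\min(m,t)$ vertices of the path. Then $N(D)\subseteq N[P]$. Indeed, if $x\in N(D)\setminus N[P]$ and $p_i$ is the last path vertex touching $x$, then $x,p_i,\dots,p_m,D$ contradicts Lemma 2.1.

Some member $B$ is anticomplete to $P$. It touches $D$ and avoids $N(D)$, so $B\subseteq D$. Let $D'$ be the component of $G[D]-N[p_m]$ containing $B$. Take for $p_{m+1}$ any vertex of $N(D')\cap D$, and replace $D$ by $D'$. ∎

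**Lemma 2.4.** *Suppose that every nonempty bramble is hit by a set from a family $\mathcal H$. Then every family of connected sets with no $m$ pairwise anticomplete members is hit by a union of $O_m(1)$ sets from $\mathcal H$.*

*Proof.* Use induction on $m$; the case $m=1$ is trivial. For $m\ge2$, the connected sets that contain $m-1$ pairwise anticomplete members form a bramble. Delete a set of $\mathcal H$ hitting it, if it is nonempty. At most $m-1$ of the remaining components contain members, and induction applies to the members inside each. ∎

### 2.2 Complexity and cost

Fix a linear order on $V$. Consider expressions built from $\emptyset$, singletons and initial segments of $V$, using union, intersection, complement, the operation $N[\cdot]$, and the operation
$$\operatorname{comp}(X,Y)=\text{the union of the components of }G[X]\text{ that meet }Y.$$
The *complexity* $\operatorname{cx}(Z)$ is the least total number of occurrences of singletons, initial segments, $N$ and $\operatorname{comp}$ in an expression for $Z$. Boolean operations are not counted.

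After removing redundant constants and double complements, an expression of complexity $c$ has length $O(c+1)$. So for fixed $c$, all sets of complexity at most $c$ can be listed in polynomial time. A set of complexity $c$ in $G-Z$ has complexity $O_{c,\operatorname{cx}(Z)}(1)$ in $G$.

For a family $\mathcal P$ of disjoint sets and $Y,Q\subseteq V$, define the *cost*
$$s_{\mathcal P}(Y,Q)=\min_{Z\supseteq Y}\Big(\operatorname{cx}(Z)+\big|\{P\in\mathcal P:P\cap Q\cap Z\ne\emptyset\}\big|\Big),\qquad s_{\mathcal P}(Y)=s_{\mathcal P}(Y,V).$$
The cost is monotone in both arguments. It is subadditive in $Y$, by taking unions of the sets $Z$, and subadditive in $Q$, by taking intersections. For a vertex set $F$, the notation $s_F$ refers to the family of singletons of $F$. Thus
$$s_F(Y)=\min_{Z\supseteq Y}\big(\operatorname{cx}(Z)+|Z\cap F|\big).$$

A *gauge* is a monotone subadditive function $\sigma:2^V\to\mathbb R_{\ge0}$ with $\sigma(\emptyset)=0$. A set $Y$ is *$(\sigma,a)$-self-dominated* if every $Y'\subseteq Y$ has a subset $Q\subseteq Y'$ with $|Q|\le a$ and $\sigma(Y'\setminus N[Q])\le a$.

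**Lemma 2.5.** *Let $\sigma$ be a gauge. If $Y$ has no $M$ pairwise anticomplete subsets each with $\sigma>c$, then $Y$ is $(\sigma,O_{M,c}(1))$-self-dominated.*

*Proof.* Apply Lemmas 2.3 and 2.4 in $G[Y']$. This gives $Q\subseteq Y'$ of size $O_M(1)$ such that every component of $G[Y'\setminus N[Q]]$ has $\sigma\le c$. Group these components greedily into unions with $c<\sigma\le2c$ and a remainder with $\sigma\le c$. There are fewer than $M$ groups, so $\sigma(Y'\setminus N[Q])\le2Mc$. ∎

### 2.3 Two sampling lemmas

For a probability distribution $\nu$ on $V$, put $H_\varepsilon(\nu)=\{y:\nu(N[y])\ge\varepsilon\}$.

**Lemma 2.6.** *Let $0<\varepsilon\le1$ and $q\ge1$, and let $L$ be large enough in terms of $\varepsilon,q$. Suppose that two independent samples from $\nu$ are adjacent with probability at most $1/L$. If $q\ge2$, suppose also that they are equal with probability at most $1/L$. Let $Y_1,\dots,Y_L\subseteq H_\varepsilon(\nu)$ be pairwise anticomplete. Then there are an index $i$ and a set $S\subseteq\operatorname{supp}\nu$ with $|S|\le L$ such that every vertex of $Y_i$ touches at least $q$ vertices of $S$.*

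*Proof.* Choose $\ell$ so that $\Pr[\operatorname{Bin}(\ell,\varepsilon/2)\ge\varepsilon\ell/4]\ge3/4$ and $2^{\varepsilon\ell/4}>2(\ell+1)^{q+t}$. Let $L\ge\max(2^\ell,4\ell^2)$, and suppose that the conclusion fails. Relabel $2^\ell$ of the sets as $Y_A$, for $A\subseteq[\ell]$.

Sample $x_1,\dots,x_\ell$ independently from $\nu$. Let $y_A$ be the first vertex of $Y_A$ that touches fewer than $q$ vertices of $\{x_i:i\in A\}$. Its *trace* is $T_A=\{i:x_i\text{ touches }y_A\}$. The vertex $y_A$ depends only on the samples indexed by $A$. Hence, for uniformly random $A$, the variable $|T_A|$ stochastically dominates $\operatorname{Bin}(\ell,\varepsilon/2)$.

With probability at least $3/4$, the samples are pairwise nonadjacent and, if $q\ge2$, distinct. We can therefore fix such samples for which $|T_A|\ge\varepsilon\ell/4$ for at least half of the sets $A$. For every $A$ we then have $|T_A\cap A|<q$.

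A fixed set of size at least $\varepsilon\ell/4$ meets a random $A$ in fewer than $q$ elements with probability at most $(\ell+1)^q2^{-\varepsilon\ell/4}$. So there are more than $(\ell+1)^t$ distinct traces, and they shatter a $t$-set, say $[t]$.

In particular, $x_1,\dots,x_t$ are distinct. For each $i$ modulo $t$, choose $y_A$ with $T_A\cap[t]=\{i,i+1\}$. These vertices lie in different sets $Y_A$, so together with $x_1,\dots,x_t$ they form a ring with $2t$ terms, a contradiction. ∎

**Lemma 2.7.** *Let $x_1,\dots,x_M$ be independent random vertices. Let $J$ be an independent set such that $\Pr[v\text{ touches }x_i]\le\varepsilon$ for all $v\in J$ and all $i$. Then the following event has probability at most $M^3\varepsilon$: the $x_i$ are pairwise anticomplete, and some vertex of $J$ touches at least $t$ of them.*

*Proof.* Let $v_{ij}$ be the first vertex of $J$ touching both $x_i$ and $x_j$, if there is one. It is independent of the other samples. So, with probability at least $1-M^3\varepsilon$, no $v_{ij}$ touches a third sample. In that case the event cannot occur. If it did, say with $x_1,\dots,x_t$ having a common neighbour in $J$, then $x_1,v_{12},x_2,\dots,x_t,v_{t1}$ would be a ring. ∎

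## 3. Common neighbours of connected sets

Sets $A_1,\dots,A_r$ are *$c$-separable* if there are pairwise anticomplete sets $X_i\supseteq A_i$ of complexity at most $c$. If every two of them are $c$-separable, then all $r$ are $rc$-separable, by taking intersections. An anticomplete family of connected sets is *$c$-tangled* if no two of its members are $c$-separable.

We first treat common neighbours of separable sets. We then show that large tangled families do not exist.

**Lemma 3.1.** *There are constants $r,L$ with the following property. Let $B_1,\dots,B_r$ be $c$-separable connected sets. Let $\mathcal P$ be an anticomplete family whose members are anticomplete to every $B_j$. Then $\bigcap_jN[B_j]$ lies in a set of complexity $O_c(1)$ that meets fewer than $L$ members of $\mathcal P$.*

*Proof.* Put $\varepsilon=1/(4t^2)$. Take $L\ge1/\varepsilon$ as in Lemma 2.6 for $\varepsilon/(2t)$ and $q=1$, and take $r>2L/\varepsilon$. Let the sets $X_j\supseteq B_j$ witness separability.

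A *spider* consists of a *centre* $v\in\bigcup\mathcal P$ and, for each $j$, a link from $v$ to $B_j$ inside $X_j$, called its $j$th *leg*.

Consider two spiders with anticomplete centres $v,v'$. If $v'$ touches the $j$th leg $q_1q_2\dots$ of the first spider, then it touches the head of that leg. To see this, let $q_i$ be the first vertex it touches. For some $j'\ne j$, let $D$ be the union of $B_{j'}$ and the two $j'$th legs. Then $v,q_1,\dots,q_i,v',D$ is a ring, so $i<t$.

For a spider $S$ and a vertex $x$, let $f(S,x)$ be the fraction of the $r$ heads of $S$ that $x$ touches. Let $\Delta$ be the compact convex set of distributions on spiders under which each member of $\mathcal P$ contains the centre with probability at most $1/L$.

*Claim.* If $S,S'$ are independent samples from $\pi\in\Delta$ and $v'$ is the centre of $S'$, then $\mathbb E f(S,v')\ge\varepsilon$.

Suppose not, and sample spiders $S_1,\dots,S_t$ with centres $v_1,\dots,v_t$. Add the number of pairs of centres lying in a common member of $\mathcal P$ to $2\sum_{i\ne i'}f(S_i,v_{i'})$. The expectation is at most $3t^2\varepsilon<1$.

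Hence, in some outcome, the centres are pairwise anticomplete, and for more than $r/2\ge t$ indices $j$ no centre touches the $j$th leg of another spider. Say these indices include $1,\dots,t$. Let $D_j$ be the union of $B_j$ and the $j$th legs of $S_j$ and $S_{j+1}$, where $S_{t+1}=S_1$. Then $v_1,D_1,\dots,v_t,D_t$ is a ring. This contradiction proves the claim.

We now find a bounded set $Q\subseteq\bigcup\mathcal P$ such that the spiders whose legs avoid $N[Q]$ have their centres in fewer than $L$ members of $\mathcal P$. If $\Delta$ is empty, take $Q=\emptyset$.

Otherwise, the claim and minimax give a distribution in $\Delta$, with centre distribution $\nu$, such that
$$\mathbb E_{S\sim\pi,\;x\sim\nu}f(S,x)\ge\varepsilon\qquad\text{for all }\pi\in\Delta.\tag{1}$$
Two samples from $\nu$ touch with probability at most $1/L$. By Lemma 2.6, for all but fewer than $L$ indices $j$, the set $X_j\cap H_{\varepsilon/(2t)}(\nu)$ is dominated by at most $L$ vertices of $\bigcup\mathcal P$. Let $Q$ be the union of these dominating sets.

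A spider whose legs avoid $N[Q]$ satisfies $\mathbb E_{x\sim\nu}f(S,x)\le L/r+\varepsilon/2<\varepsilon$. If $L$ such spiders had centres in different members of $\mathcal P$, the uniform distribution on them would violate (1). So $Q$ is as required.

Finally, $N[Q]$ avoids every $B_j$. Let $X'_j$ be the component of $G[X_j\setminus N[Q]]$ containing $B_j$. The set $\bigcap_jN[X'_j]$ has complexity $O_c(1)$. Each of its vertices in $\bigcup\mathcal P$ is the centre of a spider whose legs avoid $N[Q]$. ∎

Suppose a connected set $A$ has a specified *root*, and $u\notin A$. Let $A(u)$ be the component of $G[A\setminus N(u)]$ containing the root. Put $A(u)=\emptyset$ if $u$ is adjacent to the root.

**Lemma 3.2.** *For every $m'\ge2$ there is $m$ such that, for all $c',\rho$, the following holds when $c$ is large enough. Let $A_1,\dots,A_m$ be a $c$-tangled family of rooted sets, all contained in a set $R$ of complexity at most $\rho$. Then there are $u\in R$ and $m'$ indices $i$ such that $u\in N(A_i)$ for each of them, and the corresponding sets $A_i(u)$ form a $c'$-tangled family.*

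*Proof.* Suppose not. Let $\ell$ be the Ramsey number for $(m',2r-1)$. For an $\ell$-set $S\subseteq[m]$, put $W_S=R\cap\bigcap_{i\in S}N(A_i)$.

We first show that $W_S$ lies in a set $Z_S$ of complexity $O_{m',c'}(1)$ that meets only $O_{m'}(1)$ of the sets $A_j$ with $j\notin S$.

The empty set is separable from every set. So by Ramsey's theorem, each $u\in W_S$ has a set $S'\subseteq S$ of $2r-1$ indices for which the sets $A_i(u)$ are pairwise $c'$-separable. Partition $W_S$ according to a choice of $S'$. In each class, apply the majority theorem to the orders given by $|A_i(u)|$, for $i\in S'$, with ties broken arbitrarily. This gives a bounded subset $U$ of the class.

For $u\in U$ and $i\in S'$, extend $A_i(u)$ by one vertex $b_i\in A_i$ to a connected set $B_i(u)$ containing the root. These sets are $O_{c'}(1)$-separable: replace the witnesses $X_i\supseteq A_i(u)$ by $(X_i\cup\{b_i\})\setminus\bigcup_{j\ne i}N[b_j]$.

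If $|A_i(y)|\le|A_i(u)|$, then $y$ touches $B_i(u)$, since otherwise $B_i(u)\subseteq A_i(y)$. So every $y$ in the class touches $r$ of the sets $B_i(u)$ for some $u\in U$. Apply Lemma 3.1 with $\mathcal P=\{A_j:j\notin S\}$, for every class, every $u\in U$ and every choice of $r$ indices. The union of the resulting sets is the required $Z_S$.

Choose a random set $M\subseteq[m]$ of size $4t\ell+2$. The expected number of pairs $(S,j)$ with $S\subseteq M$, $j\in M\setminus S$ and $Z_S\cap A_j\ne\emptyset$ is $O_{m'}(1/m)$. So, for $m$ large in terms of $m'$ alone, we can fix $M$ with no such pair.

Let $Z$ be the union of $Z_S\cap Z_{S^*}$ over all disjoint $\ell$-sets $S,S^*\subseteq M$. The graph $G'=G[R\setminus Z]$ contains every $A_i$ with $i\in M$, and each of its vertices touches fewer than $2\ell$ of these sets.

Thus every connected set $P$ of at most $t$ vertices of $G'$ is anticomplete to more than half of them. Those sets all lie in one component $D(P)$ of $G'-N[P]$, since otherwise two of them would be $O_{m',c',\rho}(1)$-separable. The sets $D(P)$ pairwise intersect, so they form a bramble. But no $P$ touches $D(P)$, contrary to Lemma 2.3 in $G'$. ∎

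**Proposition 3.3.** *There are constants $m_0,c_0$ such that no family of $m_0$ sets is $c_0$-tangled.*

*Proof.* An *$(m,c)$-configuration* consists of:

- an induced path $\Pi$ with ends $p,q$, possibly equal;
- a $c$-tangled family $A_1,\dots,A_m$ anticomplete to $\Pi$;
- vertices $x_i,y_i\in N(A_i)$, possibly equal, such that the sets $A_i\cup\{x_i,y_i\}$ are pairwise anticomplete, $N(x_i)\cap\Pi=\{p\}$, and $N(y_i)\cap\Pi=\{q\}$.

By Lemma 2.1, the path in any configuration has fewer than $t$ vertices.

A large enough tangled family gives a configuration with any prescribed parameters. Apply Lemma 3.2 with $R=V$, let $\Pi=u$, use the sets $A_i(u)$, and choose $x_i=y_i$ in $A_i\cap N(A_i(u))$.

We next show that, for any $m',c'$, a configuration with suitable parameters $m,c$ gives an $(m',c')$-configuration with a longer path. Root each $A_i$ at a neighbour of $x_i$. Let $R$ consist of the vertices outside $N[\Pi]$ that touch at most one $x_i$. It contains every $A_i$ and has complexity $O_m(1)$.

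Lemma 3.2 gives $u\in R$ and $m'+2$ indices. For one of these indices $j$, extend $\Pi$ from $q$ to $u$ by a link inside $A_j\cup\{y_j\}$. Among the other indices, keep $m'$ for which $x_i$ does not touch $u$. For each kept index, retain $x_i$, replace $y_i$ by a vertex of $A_i\cap N(A_i(u))$, and replace $A_i$ by $A_i(u)$. This is the required configuration.

Choosing the parameters backwards, we can perform this step $t$ times. That is a contradiction. ∎

**Corollary 3.4.** *There is a constant $d\geq2$ with the following property. Let $B_1,\dots,B_m$ be pairwise anticomplete connected sets, and let $W$ be the set of vertices touching at least $d$ of them. Let $\mathcal P$ be an anticomplete family such that each vertex of $\bigcup\mathcal P$ touches at most one $B_i$. Then $s_{\mathcal P}(W)=O_m(1)$.*

*Proof.* By Proposition 3.3 and Ramsey's theorem, we can choose $d$ so that any $d-1$ of the sets include $r$ that are $rc_0$-separable.

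Let $Q_i$ consist of the vertices of $\bigcup\mathcal P$ that touch no $B_j$ with $j\ne i$. Every vertex of $W$ touches some $r$ sets, other than $B_i$, that are $rc_0$-separable. Apply Lemma 3.1 to each such $r$-tuple and the family $\{P\cap Q_i:P\in\mathcal P\}$. This gives $s_{\mathcal P}(W,Q_i)=O_m(1)$. Now sum over $i$. ∎

The constant $d$ is fixed from now on.

**Corollary 3.5.** *Let $Y$ be $(\sigma,a)$-self-dominated, and let $\mathcal P$ be an anticomplete family. Among any $ad+1$ pairwise anticomplete connected sets there is one, $C$, such that $s_{\mathcal P}(Y\setminus Y_0,C)=O_a(1)$ for some $Y_0\subseteq Y$ with $\sigma(Y_0)\le a$.*

*Proof.* Let $W$ be the set of vertices touching at least $d$ of the sets. Apply self-domination to $Y\setminus W$. This gives $Q\subseteq Y\setminus W$ with $|Q|\le a$ such that $Y_0=Y\setminus(W\cup N[Q])$ has $\sigma(Y_0)\le a$.

Some set $C$ of the family is anticomplete to $Q$, so $s_{\mathcal P}(N[Q],C)\le2a$. Corollary 3.4, applied to $\{P\cap C:P\in\mathcal P\}$, gives $s_{\mathcal P}(W,C)=O_a(1)$. ∎

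## 4. From splitting to brambles

A gauge $\kappa$ is *$g$-splitting* if, for every gauge $\sigma\le\kappa$ and every $c\ge0$, each set with $\sigma>g(c)$ has two anticomplete subsets with $\sigma>c$. By iteration, a set with large enough $\sigma$ then has any prescribed number of pairwise anticomplete subsets with $\sigma>c$.

In this section, $G[F]$ has treewidth less than $k$, and $\kappa\le s_F$ is a $g$-splitting gauge. Constants may also depend on $g$. Recall that $G[F]$ is $k$-colourable, has no $K_{k,k}$ subgraph, and has an orientation with all out-degrees less than $k$.

For a family $\mathcal T$ of nonempty sets, let $\tau(\mathcal T)$ be the minimum of $\kappa(Z)$ over sets $Z$ hitting $\mathcal T$. Given a list $T_1,\dots,T_m$, with repetitions allowed, a vertex is *$\gamma$-popular* if it touches more than $\gamma m$ terms. The list is *$\gamma$-sparse* if $T_i$ touches $T_j$ for at most $\gamma m^2$ ordered pairs $(i,j)$.

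**Lemma 4.1.** *Let $\mathcal T$ be a family of nonempty sets of size at most $h$, and let $\gamma>0$. If $\tau(\mathcal T)$ is large enough in terms of $h,\gamma$, then there is a $\gamma$-sparse list of $O_{h,\gamma}(1)$ members of $\mathcal T$ whose set $W$ of $\gamma$-popular vertices has $\kappa(W)=O_{h,\gamma}(1)$.*

*Proof.* **Step 1.** *If $\tau(\mathcal T)$ is large in terms of $h,\varepsilon$, there is a distribution on $\mathcal T$ such that only $O_{h,\varepsilon}(1)$ vertices of $F$ touch a random member with probability greater than $\varepsilon$.*

Take $L$ from Lemma 2.6 for $\varepsilon/h$ and $q=k$. We may assume that $|F|\ge2kL$. Let $\mathcal N$ be the set of distributions on $F$ that give each vertex mass at most $1/(2kL)$. Using the orientation, two samples from $\nu\in\mathcal N$ touch with probability at most $1/L$.

For $S\subseteq F$ with $|S|\le L$, the set of vertices touching at least $k$ vertices of $S$ has complexity $O_L(1)$. It contains at most $L+k\binom Lk$ vertices of $F$, so its $\kappa$-value is $O_L(1)$. By Lemma 2.6, among any $L$ pairwise anticomplete subsets of $H_{\varepsilon/h}(\nu)$, one therefore has $\kappa=O_L(1)$. Since $\kappa$ is splitting, $\kappa(H_{\varepsilon/h}(\nu))=O_{h,\varepsilon}(1)$.

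So for every $\nu\in\mathcal N$, some $T\in\mathcal T$ avoids $H_{\varepsilon/h}(\nu)$, and hence has $\nu(N[T])\le\varepsilon$. Minimax gives a distribution on $\mathcal T$ with $\mathbb E\,\nu(N[T])\le\varepsilon$ for all $\nu\in\mathcal N$. Fewer than $2kL$ vertices of $F$ touch $T$ with probability greater than $\varepsilon$, since the uniform distribution on $2kL$ of them would lie in $\mathcal N$.

**Step 2.** *The lemma holds without the requirement that the list be sparse.*

Put $M=\lceil ht/\gamma\rceil$, and choose $\varepsilon<1/(khM^{h+2})$. Write each member as a tuple $(T(1),\dots,T(h))$, with repetitions if necessary. For every subfamily $\mathcal T'$ and every $j$, the function
$$X\mapsto\tau(\{T\in\mathcal T':T(j)\in X\})$$
is a gauge that is at most $\kappa$.

For $j=1,\dots,h$ in turn, use splitting to replace each current family by $M$ subfamilies whose $j$th entries lie in pairwise anticomplete sets. If $\tau(\mathcal T)$ is large enough, we obtain families $\mathcal T_\alpha$, for $\alpha\in[M]^h$, to each of which Step 1 applies.

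Sample $T_\alpha\in\mathcal T_\alpha$ independently from the distributions of Step 1. Let $F'$ be $F$ without the exceptional vertices of all these distributions.

A *$j$-line* is a set of $M$ indices that differ only in coordinate $j$. Along a $j$-line, the vertices $T_\alpha(j)$ are pairwise anticomplete. Apply Lemma 2.7 to every line and every colour class of $F'$. By the choice of $\varepsilon$, there is an outcome in which each vertex of $F'$ touches fewer than $t$ of these vertices on every line.

Each vertex of $F'$ then touches at most $htM^{h-1}\le\gamma M^h$ terms of the list $(T_\alpha)$. So the popular set has complexity $O_{h,\gamma}(1)$ and contains $O_{h,\gamma}(1)$ vertices of $F$.

**Step 3.** Apply Step 2 with parameter $\gamma/(2h)$ a total of $\lceil2/\gamma\rceil$ times. Each time, use only members that avoid the earlier popular sets. Concatenate the resulting lists, which have equal length.

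At most a $\gamma/2$ fraction of the ordered pairs lie within one list. Each term touches at most a $\gamma/2$ fraction of each earlier list. Hence the concatenation is $\gamma$-sparse. Each of its $\gamma$-popular vertices is popular for one of the constituent lists. ∎

Put $\gamma_0=1/(2t^3)$. A $\gamma_0$-sparse list has $t$ pairwise anticomplete terms, by random choice. It follows that:

> **(R)** If $\mathcal T_1,\dots,\mathcal T_t$ are families of nonempty sets of size at most $t$, each with $\tau$ above a suitable constant, then there are pairwise anticomplete sets $T_j\in\mathcal T_j$.

Indeed, a set hits all unions $T_1\cup\dots\cup T_t$ with $T_j\in\mathcal T_j$ only if it hits some $\mathcal T_j$. Lemma 4.1 therefore gives $t$ pairwise anticomplete unions, and we take the $j$th part of the $j$th union.

**Lemma 4.2.** *Let $B_1,\dots,B_m$ be a $\gamma_0$-sparse list of connected sets. There is a set $Z$ with $\kappa(Z)=O_m(1)$ such that every connected set touching all the $B_i$ contains a vertex of $Z$ or a $\gamma_0$-popular vertex.*

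*Proof.* For each ordered anticomplete pair $B_i,B_j$, consider the heads of the links from $B_i$ to $B_j$ that have at least $t$ vertices. By Lemma 2.2 and (R), they are hit by a set with bounded $\kappa$. Put that set into $Z$.

Next consider each cyclic sequence $B_{i_1},\dots,B_{i_t}$ of pairwise anticomplete terms. Let $\mathcal T_j$ consist of the links from $B_{i_j}$ to $B_{i_{j+1}}$ that have fewer than $t$ vertices and touch no other term of the sequence. Pairwise anticomplete representatives of these families would give a ring with $2t$ terms. By (R), some $\mathcal T_j$ is hit by a set with bounded $\kappa$. Put that set into $Z$ too.

Suppose that a connected set $U$ touches all the $B_i$ and avoids both $Z$ and the popular vertices. For each ordered anticomplete pair, fix a link inside $U$. It has fewer than $t$ vertices, and so touches at most $t\gamma_0m$ terms.

Choose $i_1,\dots,i_t$ independently and uniformly. With probability at least $1-t^2\gamma_0-t^3\gamma_0>0$, the chosen terms are pairwise anticomplete and each link between consecutive terms touches no other chosen term. For this sequence, every $\mathcal T_j$ has a member avoiding $Z$, a contradiction. ∎

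**Proposition 4.3.** *Every bramble is hit by a set with bounded $\kappa$.*

*Proof.* Let $c$ be the threshold in Lemma 4.1 for $h=t$ and $\gamma=\gamma_0$. We may assume that no set $Z$ with $\kappa(Z)\le c$ hits the bramble. For each such $Z$, Lemma 2.3 in $G-Z$ gives a connected set $P(Z)\subseteq V\setminus Z$ of size at most $t$ that touches every member avoiding $Z$.

The family of all sets $P(Z)$ has $\tau>c$. Take a list $P(Z_1),\dots,P(Z_m)$ from Lemma 4.1, with popular set $W$, and take $Z'$ from Lemma 4.2. A member avoiding $Z_1\cup\dots\cup Z_m$ touches every $P(Z_i)$, and so meets $W\cup Z'$. Thus $Z_1\cup\dots\cup Z_m\cup W\cup Z'$ hits the bramble. ∎

## 5. The cost function is splitting

Fix an independent set $J$. Call a set *tight* if any $t$ of its vertices, not necessarily distinct, have a common neighbour in $J$. Tight sets are disjoint from $J$. Define the gauge
$$\kappa_J(Y)=\min\big\{\,j+s_J\big(Y\setminus(T_1\cup\dots\cup T_j)\big): j\ge0,\ T_1,\dots,T_j\text{ tight}\,\big\}.$$
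Then $\kappa_J\le s_J$. We first prove that $\kappa_J$ is splitting. We then use Section 4 to show that tight sets have bounded $s_J$, so that $\kappa_J$ and $s_J$ differ by at most a constant factor.

**Lemma 5.1.** *For every tight set $T$ there are bounded sets $Q\subseteq T$ and $S\subseteq J$ with $T\subseteq N[Q]\cup N[S]$.*

*Proof.* Put $\varepsilon=1/(2t^3)$. Take $L$ from Lemma 2.6 for $\varepsilon/2$ and $q=1$, and put $M=2L/\varepsilon$. Let $Y_1,\dots,Y_M\subseteq T$ be nonempty and pairwise anticomplete.

Let $\mu$ be any distribution giving mass $1/M$ to each $Y_i$. With probability at least $1/2$, $t$ independent samples from $\mu$ are pairwise anticomplete. They always have a common neighbour in $J$. By Lemma 2.7, some $v\in J$ has $\mu(N[v])\ge\varepsilon$.

By minimax, some distribution $\nu$ on $J$ satisfies $\mathbb E_{y\sim\mu}\nu(N[y])\ge\varepsilon$ for all such $\mu$. Hence at least $\varepsilon M/2=L$ of the sets $Y_i$ lie in $H_{\varepsilon/2}(\nu)$. By Lemma 2.6, one of them is dominated by at most $L$ vertices of $J$.

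Now apply Lemma 2.5 to the gauge that assigns to $X$ the least number of vertices of $J$ dominating $X\cap T$. ∎

**Lemma 5.2.** *The gauge $\kappa_J$ is $g$-splitting for a function $g$ depending only on $t$.*

*Proof.* Let $\sigma\le\kappa_J$ be a gauge, and suppose that $Y$ has no two anticomplete subsets with $\sigma>c$. By Lemma 2.5, $Y$ is $(\sigma,a)$-self-dominated for some $a=O_c(1)$.

*Claim.* For all $j,b$, if $\sigma(Y)$ is large enough in terms of $a,j,b$, there are pairwise anticomplete vertices $u_1,\dots,u_j$ such that $\sigma(Y\cap L_i)>b$ for $0\le i\le j$, where
$$L_0=V\setminus\bigcup_iN[u_i],\qquad L_i=N(u_i)\setminus\bigcup_{i'\ne i}N[u_{i'}]\quad(i\ge1).$$

The case $j=0$ is trivial. Suppose that we have $j$ such vertices for a much larger value $b'$. Put
$$T_i=\{u:\sigma((Y\cap L_i)\setminus N[u])\le b\}.$$
Each $T_i$ is tight. Otherwise, take $t$ of its vertices with no common neighbour in $J$. The intersection of their closed neighbourhoods has $s_J\le3t$, and so $\sigma(Y\cap L_i)\le tb+3t<b'$, a contradiction.

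Therefore $Y'=(Y\cap L_0)\setminus\bigcup_iT_i$ has $\sigma(Y')\ge b'-j-1$. Singletons have $\sigma\le2$. So for large $b'$, self-domination gives $u\in Y'$ with $\sigma(Y'\cap N(u))>b$. Taking $u_{j+1}=u$ proves the claim.

Apply the claim with $j=ad+1$. The sets $\{u_i\}\cup(J\cap L_i)$, for $1\le i\le j$, are connected and pairwise anticomplete. By Corollary 3.5, for some $i$ there is a set $Z$ such that $\sigma(Y\setminus Z)\le a$ and $\operatorname{cx}(Z)+|Z\cap J\cap L_i|=O_a(1)$. Hence
$$\sigma(Y\cap L_i)\le a+s_J(Z\cap L_i)=O_a(1).$$
For large $b$ this is a contradiction. So $\sigma(Y)=O_c(1)$. ∎

The next lemma does not involve $J$.

**Lemma 5.3.** *Let $\Omega\subseteq V$, let $\mathcal P$ be the family of components of $G-\Omega$, and write $s=s_{\mathcal P}$. If $\Omega$ is $(s,a)$-self-dominated, then $s(\Omega)=O_a(1)$.*

*Proof.* Call the members of $\mathcal P$ *blocks*, and order them by their least vertices. A *prefix* is the union of an initial sequence of blocks. For $Q\subseteq V\setminus\Omega$, put
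$$h(Q)=s(\Omega,Q),\qquad M(Q)=\{u\in\Omega:N(u)\cap Q\text{ meets at least }d\text{ blocks}\}.$$
The function $h$ is integer-valued, monotone and subadditive. Adding vertices of a single block increases it by at most 1. We need two facts.

1. If $P$ is a prefix with $h(P)\le c$, then $s(M(P))=O_c(1)$.
2. Let $u\in\Omega$ and $Q\subseteq N(u)\setminus\Omega$, with $h(Q)\le c$. If $u$ touches fewer than $d$ blocks of a prefix $P$, then $s(M(Q),P)=O_c(1)$.

For fact 1, let $Z\supseteq\Omega$ attain $h(P)$. Call the at most $c$ blocks meeting $Z\cap P$ *exceptional*. By Corollary 3.4, the vertices touching at least $d$ exceptional blocks form a set with $s=O_c(1)$.

Let $I$ be the initial segment of $V$ that ends at the least vertex of the last block of $P$, and put $X=\operatorname{comp}(V\setminus Z,I)$. Then $X\subseteq P$, and $X$ contains every nonexceptional block of $P$. So $N(X)$ contains all the remaining vertices of $M(P)$ and meets only exceptional blocks. This proves fact 1.

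For fact 2, let $Z\supseteq\Omega$ attain $h(Q)$, and call the blocks meeting $Z\cap Q$ exceptional. The vertices touching at least $d$ of them are handled as before. Every other vertex of $M(Q)$ has a neighbour in $X=N(u)\setminus Z$. Since $X$ avoids $\Omega$, the set $N[X]$ meets only blocks that touch $u$. This proves fact 2.

*Claim.* For all $j,b$, if $s(\Omega)$ is large enough in terms of $a,j,b$, there are a prefix $P$, vertices $u_1,\dots,u_j\in\Omega$, and sets $Q_i\subseteq N(u_i)\setminus(\Omega\cup P)$ such that:

- the sets $\{u_i\}\cup Q_i$ are pairwise anticomplete;
- each $u_i$ touches fewer than $d$ blocks of $P$;
- $h(P)>b$, and $h(Q_i)>b$ for every $i$.

For $j=0$, take $P=V\setminus\Omega$. Suppose that we have such a system for $j$ and a much larger value $b'$. Choose a prefix $P'\subseteq P$ with $h(P')=b+1$, and sets $Q_i'\subseteq Q_i$ with $h(Q_i')=b+d$. Let
$$B=\{u\in\Omega:h(N(u)\cap P)\le b+(j+1)d\}.$$

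Self-domination gives $S\subseteq B$ with $|S|\le a$ and $s(B\setminus N[S])\le a$. Therefore
$$s(B,P)\le h(P\cap N[S])+s(B,P\setminus N[S])\le a\big(b+(j+1)d\big)+3a.$$
By facts 1 and 2, the sets $M(P')$ and $M(Q_i')$ also have $s(\cdot,P)=O_{b}(1)$. Moreover $s(N[u_i],P)\le d+1$.

Since $s(\Omega,P)>b'$, some $u\in\Omega$ lies outside $B$, $M(P')$, and all the sets $M(Q_i')$ and $N[u_i]$. Put $u_{j+1}=u$. Obtain $Q_{j+1}$ from $N(u)\cap P$ by deleting the blocks of $P'$ and the blocks touching any of $u_1,\dots,u_j$. This deletes vertices from fewer than $(j+1)d$ blocks, so $h(Q_{j+1})>b$.

For $i\le j$, replace $Q_i$ by $Q_i'\setminus N(u)$. This set has $h>b$, because $u\notin M(Q_i')$. It is anticomplete to $Q_{j+1}$, since it lies outside $P$. Finally, replace $P$ by $P'$. This proves the claim.

Apply the claim with $j=ad+1$. Corollary 3.5, applied to the sets $\{u_i\}\cup Q_i$, gives $h(Q_i)=O_a(1)$ for some $i$. For large $b$ this is a contradiction. ∎

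**Lemma 5.4.** *Every tight set $Y$ has bounded $s_J(Y)$.*

*Proof.* Subsets of tight sets are tight, and $s_J(N[v])\le3$ for $v\in J$. So by Lemma 5.1, $Y$ is $(s_J,O(1))$-self-dominated. By Corollary 3.5, there is a constant $c$ such that only boundedly many pairwise anticomplete connected sets $C$ can satisfy $s_J(Y,C)>c$.

By Lemma 5.2, Proposition 4.3 applies to $\kappa_J$. Together with Lemma 2.4, it shows that all such sets $C$ are hit by a set $Z\cup T_1\cup\dots\cup T_j$. Here the $T_i$ are tight, and $j$, $\operatorname{cx}(Z)$ and $|Z\cap J|$ are bounded. Add $N[Z\cap J]$ to $Z$. This keeps its complexity bounded and adds no vertex of $J$.

Work in $G'=G-Z$, with $\Omega=(Y\cup T_1\cup\dots\cup T_j)\setminus Z$, and let $\mathcal P$ be the family of components of $G'-\Omega$. Every $D\in\mathcal P$ satisfies $s_J(Y,D)\le c$.

By Lemma 5.1, every $Y'\subseteq\Omega$ is dominated by boundedly many vertices of $Y'\cup J$. A vertex of $J\cap Z$ has no neighbour in $G'$. For $v\in J\setminus Z$, the set $N_{G'}[v]$ meets just one member of $\mathcal P$. Hence $\Omega$ is $(s_{\mathcal P},O(1))$-self-dominated in $G'$.

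Lemma 5.3 now gives a set $Z'\supseteq\Omega$ of bounded complexity that meets only boundedly many members $D_1,\dots,D_p$ of $\mathcal P$. Consequently,
$$s_J(Y)\le s_J\Big(Y,V\setminus\bigcup_iD_i\Big)+pc\le\operatorname{cx}(Z\cup Z')+|Z\cap J|+pc.\qquad∎$$

**Theorem 5.5.** *If $G[F]$ has treewidth less than $k$, then $s_F$ is $g$-splitting for a function $g$ depending only on $t$ and $k$.*

*Proof.* For an independent set $J$, Lemma 5.4 gives $s_J\le C\kappa_J$ for a constant $C$. By Lemma 5.2 and rescaling, $s_J$ is $g_1$-splitting for a fixed function $g_1$.

Partition $F$ into independent sets $J_1,\dots,J_k$. Let $\sigma\le s_F$ be a gauge, and suppose that $Y$ has no two anticomplete subsets with $\sigma>c$. The function
$$\sigma_i(X)=\min_{X'\subseteq X}\big(\sigma(X')+s_{J_i}(X\setminus X')\big)$$
is a gauge that is at most both $\sigma$ and $s_{J_i}$. Hence $\sigma_i(Y)\le g_1(c)$.

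Let $Y_i$ attain the minimum for $\sigma_i(Y)$. Intersecting the sets that attain $s_{J_i}(Y\setminus Y_i)$ gives $s_F(Y\setminus\bigcup_iY_i)\le\sum_is_{J_i}(Y\setminus Y_i)$. Therefore $\sigma(Y)\le\sum_i\sigma_i(Y)\le kg_1(c)$. ∎

## 6. A recursive decomposition

Fix $F\subseteq V$ such that $G[F]$ has treewidth less than $k$. For a constant $c^*$, call a set $Z$ *valid* if $\operatorname{cx}(Z)\le c^*$ and $|Z\cap F|\le c^*$.

The *resolved* sets form the least family of subsets of $V$ closed under the following rule: $D$ is resolved if, for some valid $Z$, every component of $G-Z$ meeting $D$ is resolved. Subsets of resolved sets are resolved.

**Theorem 6.1.** *There is a constant $c^*$ for which $V$ is resolved.*

*Proof.* By Theorem 5.5, Section 4 applies with $\kappa=s_F$. Let $\beta\ge1$ be an integer bound from Proposition 4.3. We begin with three observations.

**(A)** *If $D$ is unresolved and $s_F(N(D)\cup W)\le c^*$, then some component of $G[D\setminus W]$ is unresolved.*

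Take a valid $Z\supseteq N(D)\cup W$. Some unresolved component of $G-Z$ meets $D$, and it lies inside a component of $G[D\setminus W]$.

**(B)** *If $D$ is unresolved and $s_F(N(D))+\beta\le c^*$, then $D$ has anticomplete connected unresolved subsets $U,U'$ with $s_F(N(U)\cap D)\le\beta$.*

Consider all unresolved components of the graphs $G[D\setminus W]$ with $s_F(W)\le\beta$. By (A), no set with $s_F\le\beta$ hits them all. So they do not form a bramble.

**(C)** *Anticomplete connected sets $U,U'\subseteq D$ extend to anticomplete connected sets $A,A'\subseteq D$ with $N(A)\cap D=N(A')\cap D\subseteq N(U)$.*

Let $A'$ be the component of $G[D]-N[U]$ containing $U'$. Let $A$ be the component of $G[D]-N[A']$ containing $U$.

**Choice of constants.** Put $m=\lceil d/\gamma_0\rceil$. There is an integer constant $a$ with the following property.

> **(D)** If $B_1,\dots,B_m$ are pairwise anticomplete connected sets with $|F\cap\bigcup_iN(B_i)|\le2\beta m$, then some set $Z^*$ with $s_F(Z^*)\le a$ meets every connected set touching all the $B_i$.

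Indeed, the list is $\gamma_0$-sparse, and its popular vertices touch at least $d$ terms. At most $2\beta m$ vertices of $F$ touch two terms. Apply Corollary 3.4 to each colour class of the rest of $F$, and intersect the resulting sets. This shows that the popular set has bounded $s_F$. Lemma 4.2 then gives (D).

Now put
$$b=a+\beta+\beta(2\beta m+a+\beta),\qquad c_i=2^{m-i}(a+b),\qquad c^*=2^m(a+b).$$

**A minimal chain.** Suppose that $D_0=V$ is unresolved. For $i=1,\dots,m$, choose anticomplete connected sets $B_i,D_i\subseteq D_{i-1}$ such that $D_i$ is unresolved and
$$W_i:=N(B_i)\cap D_{i-1}=N(D_i)\cap D_{i-1},\qquad s_F(W_i)\le c_i,\qquad |W_i\cap F|\le2\beta.\tag{2}$$
Subject to this, choose $|D_i|$ minimum.

Both $N(B_i)$ and $N(D_i)$ lie in $W_1\cup\dots\cup W_i$. So (B) and (C) show that each choice is possible. The sets $B_i$ are pairwise anticomplete, and (D) gives a set $Z^*$.

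By (A), take an unresolved component of $G[D_m\setminus Z^*]$. By (B), find anticomplete connected unresolved sets $U,U'$ inside it. At this point,
$$s_F(N(U)\cap D_m)\le a+\beta,\qquad |N(U)\cap F|\le2\beta m+a+\beta.$$

While $Q=N(U)\cap F$ has more than $2\beta$ vertices, shrink $U$ as follows. The connected sets containing more than half of $Q$ form a bramble. Hit it by a set $W$ with $s_F(W)\le\beta$, and replace $U$ by an unresolved component of $G[U\setminus W]$. The new set has at most $\beta+|Q|/2<|Q|$ neighbours in $F$.

When this process stops,
$$s_F(N(U)\cap D_m)\le b,\qquad |N(U)\cap F|\le2\beta.$$
All these uses of (A) and (B) are allowed, since $b+\sum_ic_i\le c^*$.

**Improving the chain.** For some $i$ we have $N(U)\cap W_i\subseteq Z^*$. Otherwise, adding to $U$ one neighbour from each $W_i\setminus Z^*$ would contradict (D). For this $i$,
$$s_F(N(U)\cap D_{i-1})\le a+b+\sum_{j>i}c_j=c_i.$$

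Apply (C) to $U,U'$ inside $D_{i-1}$. We obtain $A,A'$ with a common neighbourhood $S\subseteq N(U)$ in $D_{i-1}$. They are distinct components of $G[D_{i-1}]-S$.

The connected set $B_i$ avoids $S$, because it is anticomplete to $U$. Hence it is anticomplete to at least one of $A,A'$. That set avoids $W_i$ and meets $D_i$, so it lies in $D_i$. It contains one of $U,U'$ and misses the other, so it is an unresolved proper subset of $D_i$.

Use this set in place of $D_i$, and the other of $A,A'$ in place of $B_i$. The new pair satisfies (2), contrary to the minimality of $|D_i|$. ∎

## 7. The algorithm

We now prove Theorem 1.1. List the family $\mathcal Z$ of all sets of complexity at most $c^*$. It has polynomial size and does not depend on the solution.

A *labelled set* is a pair $(P,X)$ with $X\subseteq P\subseteq V$. We usually denote it just by $P$, and take unions and restrictions coordinatewise. With $V=\{v_1,\dots,v_n\}$, its *score* is
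$$\Big(w(X),\ \sum_{v_i\in P}3^i+\sum_{v_i\in X}3^i\Big),$$
and scores are compared lexicographically. Scores are additive over disjoint unions, and distinct labelled sets have distinct scores.

We use the standard finite-state property of CMSO$_2$ [7, 9]. Consider labelled graphs of treewidth less than $k$ with at most $c^*$ numbered boundary vertices. Each can be assigned, in polynomial time, one of finitely many *types*, so that:

- the type determines whether $\psi$ holds;
- when two such graphs are glued along a common labelled boundary, their types determine whether the result has treewidth less than $k$ and, if it does, its type.

For disjoint labelled sets $P,Q$, the *type of $P$ over $Q$* is the type of $G[P\cup Q]$ with boundary $Q$. We discard any set for which this graph has treewidth at least $k$.

**The table.** There is an entry $T[Z,Q,C,\theta]$ for each $Z\in\mathcal Z$, each labelled $Q\subseteq Z$ with at most $c^*$ vertices, each component $C$ of $G-Z$, and each type $\theta$. Entries are initially undefined. A defined entry is a labelled subset of $C$ of type $\theta$ over $Q$.

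For a family $\mathcal D$ of components of $G-Z$, consider unions of current entries $T[Z,Q,C,\cdot]$, one for each $C\in\mathcal D$. Let $\operatorname{best}(Z,Q,\mathcal D,\theta)$ be the highest-scoring such union of type $\theta$ over $Q$, if one exists. It can be computed in polynomial time: add the components one at a time, and keep the best union of each type.

**A round.** For all $(Z,Q,C)$ and all $(Z',Q',\theta')$, let $\mathcal D$ consist of the components of $G-Z'$ meeting $C$. Form the candidate
$$C\cap\big(Q'\cup\operatorname{best}(Z',Q',\mathcal D,\theta')\big),$$
when it is defined. Compute its type $\theta$ over $Q$. Store it in $T[Z,Q,C,\theta]$ if that entry is undefined or has a lower score.

Run $n|\mathcal Z|$ rounds. Then examine all sets $Q\cup\operatorname{best}(Z,Q,\mathcal D,\theta)$ in which $\mathcal D$ consists of all components of $G-Z$. Output the highest-scoring feasible one, or report that there is none. The running time is polynomial.

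**Correctness.** Only feasible solutions are output. Suppose that one exists, and let $F$ be the feasible labelled set of highest score. Define valid and resolved sets with respect to $F$.

Let $Z$ be valid, and let $D$ be a union of components of $G-Z$. Then $F\cap D$ has the highest score among labelled subsets of $D$ of its type over $F\cap Z$. Otherwise, substituting a better subset would improve $F$.

Call a pair $(Z,C)$, with $Z$ valid, *finished* once $F\cap C$ is stored in an entry $T[Z,F\cap Z,C,\cdot]$. By the previous paragraph, this entry never changes again. Also, if $(Z,C)$ is finished for all $C\in\mathcal D$, then
$$\operatorname{best}(Z,F\cap Z,\mathcal D,\theta)=F\cap\bigcup\mathcal D$$
for the appropriate type $\theta$.

Suppose now that $Z,Z'$ are valid and that $(Z',C')$ is finished for every component $C'$ of $G-Z'$ meeting $C$. Then the next round considers the candidate $F\cap C$, and so finishes $(Z,C)$.

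This is exactly the rule defining resolved sets. At most $n|\mathcal Z|$ sets occur as components of the graphs $G-Z$, so the rule stabilizes on them within that many rounds. Hence every pair $(Z,C)$ with $Z$ valid and $C$ resolved is finished at the end.

By Theorem 6.1, there is a valid $Z$ such that all components of $G-Z$ are resolved. For this $Z$, the final step considers $F$, and the algorithm outputs it. ∎
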